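\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CH}{\mathbb C\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{others}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}{Definition}

\title[Negatively curved K\"ahler metrics on ball quotients]{Negatively curved K\"ahler metrics on compact ball quotients, their deformations, and pseudoisotopies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the space of K\"ahler metrics of negative sectional curvature on a compact complex manifold can be disconnected. Every compact ball quotient of complex dimension at least five has finite covers with arbitrarily many such metrics in one K\"ahler class, no two of which can be joined even through negatively curved Riemannian metrics. In larger dimensions we also obtain nontrivial higher homotopy groups.
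\end{abstract}
\maketitle

\section{Introduction}

Let $X=\CH^n/\Gamma$ be a compact complex-hyperbolic manifold, with locally symmetric metric $g_0$ and K\"ahler form $\omega_0$. Denote by $\M(X)$ the space of Riemannian metrics of negative sectional curvature on $X$, with the smooth topology. Let $\K(X)\subset\M(X)$ consist of those which are K\"ahler for the given complex structure, with K\"ahler class $[\omega_0]$.

Whether the negatively curved metrics on a closed manifold form a connected space is an old question, recorded by Burns and Katok \cite[Question 7.1]{BK}. On a Riemann surface the answer is yes, by Hamilton's work on the Ricci flow \cite{Ham}. Farrell and Ontaneda \cite{FO} proved that in real dimension at least ten there are always infinitely many components. For the Teichm\"uller space of negatively curved Riemannian metrics on complex-hyperbolic manifolds, see \cite{FS}.

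These results leave the K\"ahler case open. The metrics of \cite{FO} are images of a given metric under diffeomorphisms. If such an image of $g_0$ is K\"ahler for the original complex structure, then it equals $g_0$, by the uniqueness of K\"ahler--Einstein metrics. There are also reasons to expect the K\"ahler case to behave differently. Siu's rigidity theorem \cite{Siu} excludes exotic K\"ahler structures on $X$ for $n\geq2$. The K\"ahler--Ricci flow deforms every metric of $\K(X)$ to $g_0$ \cite{Cao}. Finally, the K\"ahler metrics of negative \emph{bisectional} curvature form a convex set. We show that $\K(X)$ can nevertheless be disconnected.

\begin{main}\label{A}
Let $X$ be a compact complex-hyperbolic manifold of complex dimension $n\geq5$, and let $\nu\geq1$. There are a finite cover $X'$ of $X$ and metrics $g_1,\dots,g_\nu\in\K(X')$ such that $g_0,g_1,\dots,g_\nu$ lie in distinct path components of $\M(X')$. In particular $\K(X')$ has more than $\nu$ path components.
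\end{main}

The curvature operators of the $g_i$ are negative on $(1,1)$-vectors. The conclusion therefore also holds for strongly negative curvature in the sense of Siu.

The paper is organized as follows. Section 2 recalls the results of Farrell and Ontaneda. We then show that the component of a metric modified near a closed geodesic can be read off from a single function with convex level sets.

Section 3 contains the main construction. It converts a strictly plurisubharmonic function, with no critical points off the geodesic, into a negatively curved K\"ahler metric which agrees with $g_0$ far away.

In Section 4 we apply this to functions provided by a theorem of Cieliebak and Eliashberg, and we prove Theorem \ref{A}. In Section 5 we construct such functions in families. The resulting statement on the higher homotopy groups of $\K(X')$ is Theorem \ref{B}.

\section{Pseudoisotopies and Negatively Curved Riemannian Metrics}

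Choose $\gamma\in\Gamma$ generating its own centralizer, and put $T=\CH^n/\langle\gamma\rangle$. In the Siegel model $\{2\re z>|w|^2\}$ we may assume
\[
\omega_0=-\ddb\log(2\re z-|w|^2),\qquad \gamma(z,w)=(e^\ell z,e^{\ell/2}\Theta w),
\]
with $\Theta$ unitary. In the holomorphic coordinates $\zeta=t+i\theta=\log z$ and $v=e^{-\zeta/2}w$, the element $\gamma$ acts by $(\zeta+\ell,\Theta v)$, and
\[
T=\{D>0,\ |\theta|<\pi/2\}/\langle\gamma\rangle,\qquad D=2\cos\theta-|v|^2.
\]
Thus $T$ is the interior of a compact manifold $\overline T$ with boundary $\{D=0\}$. Its closed geodesic is $\alpha=\{\theta=0,\ v=0\}$. We use the functions
\[
\beta=-\log D,\qquad \chi=e^{-D}-1,\qquad u=\theta^2+|v|^2.
\]
We have $\omega_0=\ddb\beta$. Moreover $\beta$ is a positive multiple of the sum of the Busemann functions at the two ends of the axis of $\gamma$. Hence $d\beta$ and $\Hess\beta$ are bounded, and $\Hess\beta\geq0$ has kernel of dimension at most one. The function $u$ is strictly plurisubharmonic on $\overline T$. So is $\chi$, since
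\[
e^D\ddb\chi=\tfrac12\cos\theta\;i\,d\zeta\wedge d\bar\zeta+i\sum dv_j\wedge d\bar v_j+i\,\partial D\wedge\bar\partial D,
\]
and $\partial D$ is a nonzero multiple of $d\zeta$ where $\cos\theta=0$. Off $\alpha$, both $u$ and $\chi$ have positive derivative along the Euler field $E$ generating the dilations of $(\theta,v)$.

\begin{lemma}\label{cover}
Every compact subset of $T$ embeds in some finite cover $X'$ of $X$ under a covering map $T\to X'$.
\end{lemma}

\begin{proof}
By Mal'cev's theorem $\Gamma$ is residually finite. The centralizer $\langle\gamma\rangle$ is then an intersection of subgroups of finite index. Choose a compact set $C\subset\CH^n$ mapping onto the given one. Only finitely many $\delta\in\Gamma\setminus\langle\gamma\rangle$ satisfy $\delta C\cap C\neq\emptyset$. Take a subgroup of finite index which contains $\gamma$ and none of these.
\end{proof}

Let $N=S^1\times S^{2n-2}$ and $I=[0,1]$. Let $\mathcal D$ be the group of diffeomorphisms of $N\times I$ which are the identity near the boundary. Let $\iota:\mathcal D\to P(N)$ be the inclusion in the space of topological pseudoisotopies of $N$. Fix $r>0$ and a normal framing of $\alpha$. The normal exponential map identifies $N\times I$ with the shell $r\leq\mathrm{dist}(\cdot,\alpha)\leq2r$. Thus $\mathcal D$ acts on $T$, and on every finite cover $X'$ in which a tube of radius larger than $2r$ about $\alpha$ embeds. We need Theorems 1 and 2 of \cite{FO} and the addendum to the latter.

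\begin{others}[Farrell--Ontaneda]\label{FO}
\emph{(a)} Let $k<2n-5$. If a class in $\pi_k(\mathcal D)$ becomes trivial in $\pi_k(\M(X'),g_0)$ under $\varphi\mapsto\varphi_*g_0$, then it becomes trivial in $\pi_k(P(N))$.

\emph{(b)} The group $\pi_k(\mathcal D)$ contains an infinite direct sum of copies of $\Z/p$ on which $\iota_*$ is injective, in the following cases: $p$ is prime, $k=2p-4$ and $2n>\max(9,6p-5)$; or $p=2$, $k=1$ and $2n\geq14$.
\end{others}

Let $\M_c(T)$ be the set of negatively curved metrics on $T$ which equal $g_0$ outside a compact set.

\begin{definition}
A smooth function $f$ on $\overline T$ is \emph{admissible} if it equals $\chi$ outside a compact subset of $T$, its critical set is $\alpha$, and its Hessian is positive definite in the directions normal to $\alpha$. It is \emph{$2$-convex} for a metric $g$ if $\tr_\Pi\Hess f>0$ for every $2$-plane $\Pi\subset\ker df$ tangent to $T$.
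\end{definition}

Families and homotopies of metrics or of admissible functions are always parametrized by finite complexes. We require a single compact set outside which all members are equal to $g_0$, respectively $\chi$. Note that $\chi$ is admissible and $2$-convex for $g_0$, being an increasing function of $\beta$.

The next proof combines two classical devices. One is a conformal change by a convex function. The other is the use of a wide tube to return slowly to the original metric, as in \cite{GT}.

\begin{proposition}\label{conformal}
For $j=0,1$, let $g^j_z$ be a family in $\M_c(T)$ and let $f^j_z$ be a family of admissible functions, with $f^j_z$ $2$-convex for $g^j_z$. If the families $f^0$ and $f^1$ are homotopic through admissible functions, then $g^0$ and $g^1$ are homotopic in $\M_c(T)$.
\end{proposition}

\begin{proof}
We drop $z$ from the notation; all constants are uniform in it. Let $f^s$ be the homotopy and put $g^s=(1-s)g^0+sg^1$. Choose $C=\{\chi\leq c\}$ so that $f^s=\chi$ and $g^s=g_0$ near $\partial C$ and outside $C$. Choose $c'$ with $f^s+c'\geq0$.

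For a plane $\Pi$, the sectional curvatures $K$ of $g$ and $\tilde K$ of $e^{2\psi}g$ satisfy
\begin{equation}\label{conf}
e^{2\psi}\tilde K=K-\tr_\Pi\Hess\psi-\bigl(|d\psi|^2-|d\psi_{|\Pi}|^2\bigr).
\end{equation}
On $C$ put $\psi^s=e^{\Lambda(f^s+c')}\geq1$. For $g=g^s$ and $\psi=\psi^s$, the right side of \eqref{conf} is at most
\[
K-\Lambda\psi^s\bigl(\tr_\Pi\Hess f^s+\Lambda|df^s|^2\bigr).
\]
Along $\alpha$ the Hessian of $f^s$ is nonnegative with one-dimensional kernel, so its trace on any plane is positive. By compactness, the bracket has a positive lower bound independent of $s$ and of large $\Lambda$. Hence $e^{2\psi^s}g^s$ is negatively curved on $C$ for large $\Lambda$.

For $j=0,1$, compactness and $2$-convexity give, again for large $\Lambda$,
\[
\tr_\Pi\Hess\psi^j=\Lambda\psi^j\bigl(\tr_\Pi\Hess f^j+\Lambda|df^j_{|\Pi}|^2\bigr)\geq0.
\]
By \eqref{conf}, the metric $e^{2\lambda\psi^j}g^j$ is negatively curved on $C$ for all $\lambda\in[0,1]$.

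Near $\partial C$ we have $\psi^s=\Psi(\beta)$, where $\Psi$ is independent of $s$, and $\Psi',\Psi''>0$ for large $\Lambda$. Given $\epsilon>0$, extend $\Psi$ to larger values of $\beta$ so that $\Psi',\Psi''\geq-\epsilon$ and $\Psi$ is eventually zero. This is possible on a long enough interval. Put $\psi^s=\Psi(\beta)$ outside $C$. There $\Hess\psi^s\geq-\epsilon(d\beta^2+\Hess\beta)$. For small $\epsilon$, formula \eqref{conf} shows that $e^{2\lambda\psi^s}g_0$ is negatively curved outside $C$ for all $\lambda\in[0,1]$.

The homotopy is the concatenation of $e^{2\lambda\psi^0}g^0$, of $e^{2\psi^s}g^s$, and of the reverse of $e^{2\lambda\psi^1}g^1$.
\end{proof}

\section{K\"ahler Metrics from Plurisubharmonic Functions}

For a K\"ahler metric $g$ write
\[
R_{i\bar jk\bar l}=-\partial_k\partial_{\bar l}g_{i\bar j}+g^{p\bar q}\,\partial_kg_{i\bar q}\,\partial_{\bar l}g_{p\bar j},\qquad
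R(A,A)=R_{i\bar jk\bar l}A^{i\bar j}A^{k\bar l},
\]
where $A$ is a Hermitian matrix. Let $x,y$ be $(1,0)$-vectors which are independent over $\R$. The sectional curvature of the plane spanned by $x+\bar x$ and $y+\bar y$ is a positive multiple of $R(A,A)$, for $A=i(x\otimes\bar y-y\otimes\bar x)\neq0$; see \cite{Siu} or \cite[Section 3]{DC}. It therefore suffices to make $R(A,A)$ negative for all $A\neq0$.

Let $\rho$ be strictly plurisubharmonic, and let $F$ satisfy $F',F''>0$. We compute the curvature of $g=\partial\bar\partial F(\rho)$. For $F=-\log(-\rho)$ this computation goes back to Klembeck \cite{Kl}. Related constructions of complete metrics of negative sectional or bisectional curvature are in \cite{Se,BG}. Put
\[
m=F'/F'',\qquad b=-m',\qquad \dot b=mb'.
\]
Let $h=\partial\bar\partial\rho$, with curvature $R^h$, and let $Q$ be the $(2,0)$-part of the $h$-Hessian of $\rho$. Put $\xi=m^{-1/2}\partial\rho$. Then $g=F'\hat g$, where $\hat g=h+\xi\otimes\bar\xi$. Define
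\begin{gather*}
\sigma=|\xi|^2_{\hat g}=\frac{|\partial\rho|_h^2}{m+|\partial\rho|_h^2},\qquad S=Q-(1-b)\,\xi\otimes\xi,\\
\kappa=1-\sigma(1-b),\qquad c=(1-\sigma)^2+b\sigma(2-\sigma).
\end{gather*}
We write $S\bar S$ for the tensor $S_{ik}\overline{S_{jl}}$.

\begin{lemma}\label{formula}
At a given point, choose a $\hat g$-unitary frame in which $\xi=(0,\dots,0,\sqrt\sigma)$. Write $A=\left(\begin{smallmatrix}A'&a\\a^*&d\end{smallmatrix}\right)$ with $d\in\R$. Then
\begin{equation}\label{curv}
\begin{split}
-\frac m{F'}R(A,A)={}&(\tr A'+\kappa d)^2+|A'|^2+2\kappa|a|^2+(c+\sigma^2\dot b)d^2\\
&+(1-\sigma)S\bar S(A,A)-mR^h(A,A).
\end{split}
\end{equation}
If $V=x+\bar x$ lies in $\ker d\rho$, then the $g$-Hessian of $\rho$ satisfies
\begin{equation}\label{hess}
\tfrac12\Hess\rho(V,V)=|x|^2_{\hat g}+\kappa|\xi(x)|^2+(1-\sigma)\re Q(x,x).
\end{equation}
\end{lemma}

\begin{proof}
Use normal coordinates for $h$. At the point we have $\rho_{ik\bar j}=0$, $\rho_{ik}=Q_{ik}$ and $\rho_{i\bar jk\bar l}=-R^h_{i\bar jk\bar l}$. Also
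\[
F'''=(1+b)F'/m^2,\qquad F''''=\bigl((1+b)(1+2b)+\dot b\bigr)F'/m^3.
\]
Introduce the tensors
\begin{gather*}
G=\hat g_{i\bar j}\hat g_{k\bar l}+\hat g_{i\bar l}\hat g_{k\bar j},\qquad
U=S_{ik}\bar\xi_j\bar\xi_l+\overline{S_{jl}}\xi_i\xi_k,\qquad
\Xi=\xi_i\bar\xi_j\xi_k\bar\xi_l,\\
M=\hat g_{i\bar j}\xi_k\bar\xi_l+\hat g_{i\bar l}\xi_k\bar\xi_j+\hat g_{k\bar j}\xi_i\bar\xi_l+\hat g_{k\bar l}\xi_i\bar\xi_j.
\end{gather*}
Let $\Phi=F(\rho)$. The chain rule and $h=\hat g-\xi\otimes\bar\xi$ give
\begin{equation}\label{third}
\Phi_{ik\bar q}=F'm^{-1/2}\bigl(S_{ik}\bar\xi_q+\hat g_{i\bar q}\xi_k+\hat g_{k\bar q}\xi_i\bigr).
\end{equation}
Hence $(m/F')\,g^{p\bar q}\Phi_{ik\bar q}\Phi_{\bar j\bar lp}=\sigma S\bar S+2U+M$. In the same way,
\begin{align*}
\frac m{F'}\Phi_{i\bar jk\bar l}={}&-mR^h+(G-M+2\Xi)+Q\bar Q\\
&+(1+b)\bigl(M-4\Xi+U+2(1-b)\Xi\bigr)+\bigl((1+b)(1+2b)+\dot b\bigr)\Xi.
\end{align*}
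Substituting $Q\bar Q=S\bar S+(1-b)U+(1-b)^2\Xi$ and subtracting, we get
\[
-\frac m{F'}R=G-(1-b)M+\bigl((1-b)(2-b)+\dot b\bigr)\Xi+(1-\sigma)S\bar S-mR^h.
\]
In the chosen frame $\Xi(A,A)=\sigma^2d^2$, and
\begin{align*}
G(A,A)&=(\tr A'+d)^2+|A'|^2+2|a|^2+d^2,\\
M(A,A)&=2\sigma\bigl(d\tr A'+2d^2+|a|^2\bigr).
\end{align*}
Completing the square in $\tr A'$ gives \eqref{curv}.

By \eqref{third}, the $(2,0)$-part of the $g$-Hessian of $\rho$ is
\[
Q-\sigma S-2\,\xi\otimes\xi=(1-\sigma)Q-(1+\kappa)\,\xi\otimes\xi.
\]
The $(1,1)$-part is $h$. Since $\xi(x)$ is purely imaginary when $V\in\ker d\rho$, this gives \eqref{hess}.
\end{proof}

Where $m$ is small and $d\rho\neq0$, the first line of \eqref{curv} is bounded below by a multiple of $b$, while the second line is $O(m)$. We therefore want $b/m$ to be large. This can be arranged while still ending with $g_0$.

\begin{definition}
An admissible function is of \emph{Stein type} if it is strictly plurisubharmonic on $\overline T$ and equals a positive multiple of $u$ plus a constant near $\alpha$. In a family, the neighborhood of $\alpha$ is required to be fixed.
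\end{definition}

\begin{proposition}\label{kahler}
Let $\rho_z$ be a family of functions of Stein type. There is a function $F$ such that $F(\rho_z)-\beta$ has compact support in $T$, and $g_z=\partial\bar\partial F(\rho_z)$ is a K\"ahler metric with $R(A,A)<0$ for all $A\neq0$. Moreover $\rho_z$ is $2$-convex for $g_z$.
\end{proposition}

\begin{proof}
Again we drop $z$. Let $O$ be a small closed tube about $\alpha$ on which $\rho$ is an affine function of $u$. The tensors $R^h$ and $Q$ are bounded on $\overline T$ with respect to $h$, hence with respect to $\hat g\geq h$. Also $|\partial\rho|_h^2\geq s_0>0$ off $O$. These bounds do not depend on $F$. We claim that the curvature and convexity assertions hold if, for a sufficiently large $\Lambda$,
\begin{equation}\label{profile}
0<\Lambda m\leq b\leq2,\qquad \dot b\geq-b/2,\qquad b\leq1\ \text{on }O.
\end{equation}

\emph{Outside $O$.} Here $1-\sigma\leq m/s_0$ and $m\leq2/\Lambda$, so we may assume $\sigma\geq1/2$. Then
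\[
\kappa\geq b/2,\qquad c+\sigma^2\dot b\geq b\sigma(2-3\sigma/2)\geq b/4.
\]
Thus the first line on the right of \eqref{curv} is at least $b|A|^2/4$. The second line has absolute value at most $C_1m|A|^2\leq(C_1/\Lambda)b|A|^2$, with $C_1$ independent of $F$. Hence $R(A,A)<0$ once $\Lambda>4C_1$. For large $\Lambda$ we also have $(1-\sigma)|Q|\leq1/2$, so \eqref{hess} is positive for $V\neq0$.

\emph{On $O$.} Here $h$ is flat and $Q=q\otimes q$, where $q$ is a multiple of $d\zeta$ with $|q|_h=1$. In the frame of Lemma \ref{formula} we have $h=\mathrm{diag}(1,\dots,1,1-\sigma)$. Therefore $\sum_{j<n}|q_j|^2+|q_n|^2/(1-\sigma)=1$. By the Cauchy--Schwarz inequality, $B=q_i\bar\xi_jA^{i\bar j}$ satisfies
\[
|B|^2\leq\sigma\bigl(|a|^2+(1-\sigma)d^2\bigr).
\]
Put $\eta=\sigma(1-b)$, so that $0\leq\eta\leq\sigma<1$. Then
\begin{align*}
S\bar S(A,A)&=(q_i\bar q_jA^{i\bar j})^2+\eta^2d^2-2(1-b)\re B^2\\
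&\geq\eta^2d^2-2\eta\bigl(|a|^2+(1-\sigma)d^2\bigr).
\end{align*}
We have $\kappa-\eta(1-\sigma)=c>0$ and $c+\sigma^2\dot b\geq(1-\sigma)^2$. So the right side of \eqref{curv} is at least
\[
|A'|^2+2c|a|^2+(1-\sigma)\bigl[(1-\sigma)(1-2\eta)+\eta^2\bigr]d^2.
\]
The square bracket is clearly positive if $\eta\leq1/2$. Otherwise it is at least $(1-\eta)(1-2\eta)+\eta^2=1-3\eta+3\eta^2>0$. Thus $R(A,A)<0$.

Since $|Q(x,x)|\leq|x|^2_{\hat g}$ on $O$, the form \eqref{hess} is positive wherever $\sigma>0$, that is, off $\alpha$. Along $\alpha$, $2$-convexity follows from admissibility. This proves the claim.

\emph{Choice of $F$.} Write $\beta=F_0(\chi)$. Then $m_0=F_0'/F_0''=De^{-D}/(1-D)$ is a smooth function of $\chi$ near $0$, with $m_0(0)=0$ and $m_0'(0)=-1$. Put $b_0=-m_0'$. Choose $\rho_*<0$, larger than the values of $\rho$ on $O$, so that on $[\rho_*,0]$
\[
\tfrac12\leq b_0\leq2,\qquad \Lambda m_0\leq\tfrac12,\qquad m_0|m_0''|\leq\tfrac14.
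\]
Let $m_1=\delta e^{-\Lambda\rho}$ and $b_1=-m_1'=\Lambda m_1$. Take $\delta>0$ so small that $b_1<1/2$ on the range of $\rho$ and $m_1(\rho_*)<m_0(\rho_*)$. The graphs of $m_0$ and $m_1$ cross exactly once in $(\rho_*,0)$.

Let $m=m_1$ below $\rho_*$. On $[\rho_*,0]$ let $m$ be a regularized minimum of $m_0$ and $m_1$ \cite[I.5.18]{De}, which differs from the minimum only very near the crossing. It is positive for $\rho<0$ and at most $\min(m_0,m_1)$. Moreover, for some $\lambda\in[0,1]$ depending on the point,
\[
b=\lambda b_0+(1-\lambda)b_1,\qquad m''\leq\lambda m_0''+(1-\lambda)m_1''.
\]
We have $b_j\geq\Lambda m_j\geq\Lambda m$ for $j=0,1$. We also have $mm_0''\leq1/4\leq b_0/2$ and $mm_1''\leq b_1^2\leq b_1/2$. Since $\dot b=-mm''$, conditions \eqref{profile} follow.

Finally, solve $F''=F'/m$. Since $m=m_0$ near $0$, we can take $F=F_0$ near $0$. Then $F(\rho)=\beta$ near $\partial\overline T$.
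\end{proof}

\begin{corollary}\label{reduction}
Let $\varphi_z$ be a family in $\mathcal D$. Suppose that $\chi\circ\varphi_z^{-1}$ is homotopic, through admissible functions, to a family of Stein type. Then on some finite cover $X'$ the family $(\varphi_z)_*g_0$ is homotopic in $\M(X')$ to a family in $\K(X')$.
\end{corollary}

\begin{proof}
Let $g_z$ be given by Proposition \ref{kahler}. The function $\chi\circ\varphi_z^{-1}$ is $2$-convex for $(\varphi_z)_*g_0$. By Proposition \ref{conformal}, the two families of metrics are homotopic in $\M_c(T)$. Using Lemma \ref{cover}, embed in a finite cover a tube containing the supports of the homotopy, of $\mathcal D$, and of the functions $F(\rho_z)-\beta$. Extend the metrics by $g_0$. The K\"ahler forms become $\omega_0+\ddb(F(\rho_z)-\beta)$, so they lie in the class $[\omega_0]$.
\end{proof}

\section{Examples}

We use regularized maxima \cite[I.5.18]{De}. They preserve strict plurisubharmonicity. Their differential at each point is a convex combination of the differentials of the functions involved. By an affine function we always mean one with positive slope.

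Fix a small tube $T_1=\{u\leq u_1\}$. Choose an affine function of $u$ which is larger than $\chi$ on $T_1$ and negative on $\overline T$. Its regularized maximum with $\chi$ is a function $\chi_0$ of Stein type. It is affine in $u$ on $T_1$, and $E\chi_0>0$ off $\alpha$.

Choose the radius $r$ of Section 2 so small that $\mathcal D$ is supported in the interior of a shell
\[
W=\{u_-\leq u\leq u_+\},\qquad 0<u_-<u_+<u_1.
\]
For $\varphi\in\mathcal D$, the functions $\chi\circ\varphi^{-1}$ and $\chi_0\circ\varphi^{-1}$ are joined by a segment of admissible functions.

Let $\E(W)$ be the space of functions on $W$ without critical points which are constant on each boundary component, with the larger value on the outer one. The following is \cite[Theorem 5.15]{CE2}, an extract from the book \cite{CE1}. We only state the case of a Stein cobordism without critical points, which is automatically flexible. It applies to $(W,u)$.

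\begin{others}[Cieliebak--Eliashberg]\label{CE}
Let $W$ be a compact complex cobordism of complex dimension greater than two. If $\E(W)$ contains a strictly plurisubharmonic function, then every path component of $\E(W)$ contains one.
\end{others}

\begin{proposition}\label{realize}
Let $n\geq3$ and $\varphi\in\mathcal D$. Then $\chi\circ\varphi^{-1}$ is homotopic, through admissible functions, to a function of Stein type.
\end{proposition}

\begin{proof}
Call an admissible function an \emph{extension} of $f\in\E(W)$ if it is an affine function of $f$ on $W$ and has positive derivative along $E$ off $W\cup\alpha$.

To construct one, first extend $f$ smoothly to a slightly larger shell $W'\subset T_1$, with $Ef>0$ on $W'\setminus W$. Choose an affine function $\ell_-$ of $u$, of small slope, which is less than $f$ on the inner boundary of $W$ and greater than $f$ on the inner boundary of $W'$. Choose an affine function $\ell_+$ of $\chi_0$, of large slope, with the same property at the outer boundaries. Use $f$ on $W$, the regularized maxima of $f$ and $\ell_\mp$ on the two collars, and $\ell_\mp$ beyond them. After an affine normalization this is an extension of $f$. If $f$ is strictly plurisubharmonic and the collars are thin, it is of Stein type.

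The extensions of a given $f$ form a convex set. They can be chosen locally continuously in $f$, because positivity of the derivative along $E$ is an open condition near $\partial W$. By a partition of unity in the parameter, functions joined by a path in $\E(W)$ have homotopic extensions.

Now $\chi_0\circ\varphi^{-1}$ is an extension of $u\circ\varphi^{-1}\in\E(W)$. By Theorem \ref{CE}, the latter is joined in $\E(W)$ to a strictly plurisubharmonic function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{FO}(b) with $p=2$ and $k=0$, there are $\varphi_0=\mathrm{id},\varphi_1,\dots,\varphi_\nu\in\mathcal D$ with distinct images in $\pi_0(P(N))$. Apply Proposition \ref{realize} and Corollary \ref{reduction} to the finite family $\varphi_1,\dots,\varphi_\nu$. We obtain a finite cover $X'$ and metrics $g_i\in\K(X')$, with $g_i$ in the path component of $(\varphi_i)_*g_0$ in $\M(X')$.

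Suppose that $g_i$ and $g_j$ lie in the same component, where $0\leq i,j\leq\nu$. Then $(\varphi_j^{-1}\varphi_i)_*g_0$ lies in the component of $g_0$. By Theorem \ref{FO}(a), the class of $\iota(\varphi_j^{-1}\varphi_i)$ is trivial, so $i=j$.
\end{proof}

\begin{corollary}
For $i\geq1$, the K\"ahler--Ricci flow starting at $g_i$ leaves $\M(X')$ in finite time. So does every other continuous deformation of $g_i$ converging smoothly to $g_0$.
\end{corollary}

\begin{proof}
The set $\M(X')$ is open, so such a deformation would otherwise join $g_i$ to $g_0$ inside it. The normalized K\"ahler--Ricci flow is a deformation of this kind by \cite{Cao}.
\end{proof}

The hypothesis $n\geq5$ enters only through Theorem \ref{FO}(b); the rest of the argument works for $n\geq3$. The passage to a cover is needed because our modification takes place in a very wide tube. We do not decide whether $\K(X)$ is disconnected for every $X$, nor what happens for $n=2$.

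\section{Higher Homotopy Groups}

Theorem \ref{CE} concerns only path components. To obtain families, we start from functions on a totally real submanifold and add a large multiple of a squared distance. This is a standard source of plurisubharmonic functions \cite{CE1}. Topologically, it amounts to suspending a pseudoisotopy.

Choose a smooth path of unitary matrices $\Theta_t$ with $\Theta_{t+\ell}=\Theta\Theta_t$. Write $v=\Theta_t(x+iy')$ with $x,y'\in\R^{n-1}$, and put $y=(\theta,y')\in\R^n$. Then $(t,x,y)$ are real coordinates on $T$, and $u=|x|^2+|y|^2$. The submanifold $L=\{y=0\}$ is totally real, so $|y|^2$ is strictly plurisubharmonic near $\alpha$. We take the tube $T_1$ of Section 4 inside this neighborhood. Note that $u$, $\chi$ and $\chi_0$ have positive derivative along $y\cdot\partial_y$ off $L$.

Let $W_0=W\cap L\cong N_0\times[u_-,u_+]$, where $N_0=S^1\times S^{n-2}$. Its coordinates are $e=(t,x/|x|)$ and $\tau=|x|^2$. Let $\E_0(W)$ and $\E_0(W_0)$ be the spaces of functions without critical points which equal $u$ near the boundary. They are the functional models of the smooth pseudoisotopy spaces of $N$ and $N_0$ \cite{HW}.

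Every family in $\E_0(W_0)$ is homotopic to one with $f\leq\tau$. To see this, compose with a suitable diffeomorphism of $[u_-,u_+]$ which is the identity near the ends. For such $f$, extend $f-\tau$ by zero and put
\[
f^s=u+\lambda(|y|^2)\cdot(f-\tau)\bigl(e,|x|^2+s|y|^2\bigr),\qquad s\in[0,1].
\]
Here $\lambda(0)=1$, $\lambda'<0$ on $[0,\epsilon)$, and $\lambda=0$ on $[\epsilon,\infty)$, with $\epsilon$ small.

These functions lie in $\E_0(W)$. Indeed, on $L$ they restrict to $f$. Where $f=\tau$ we have $d(f-\tau)=0$, so $df^s=du$; this also holds where $\lambda=0$. At the remaining points, the derivative along $y\cdot\partial_y-s|y|^2|x|^{-2}\,x\cdot\partial_x$ is
\[
2(1-s)|y|^2+2|y|^2\lambda'\cdot(f-\tau)>0.
\]
The function $f^1$ is the usual suspension of $f$ to $N_0\times D^n$ \cite{HW,Ig}, extended trivially over $N$.

Two standard facts now apply. By Igusa's theorem \cite{Ig}, suspension is $k$-connected for manifolds of dimension at least $\max(2k+7,3k+4)$. Also, a $j$-connected map induces a $(j-2)$-connected map of stable pseudoisotopy spaces; see \cite[Introduction]{Go}. The inclusion $N_0\subset N$ is $(n-2)$-connected. Together these give the following.

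\begin{others}[Igusa]\label{Ig}
If $k\geq1$ and $n\geq3k+7$, then suspension induces a surjection $\pi_k(\E_0(W_0))\to\pi_k(\E_0(W))$.
\end{others}

\begin{proposition}\label{families}
Let $k\geq1$ and $n\geq3k+7$. Let $\varphi_z$ be a based family in $\mathcal D$, parametrized by a finite wedge of $k$-spheres. Then $\chi\circ\varphi_z^{-1}$ is homotopic, through admissible functions, to a family of Stein type.
\end{proposition}

\begin{proof}
Since $\chi_0$ is affine in $u$ on $T_1$, every element of $\E_0(W)$ extends by $\chi_0$ to an admissible function, after a fixed affine change. By Theorem \ref{Ig} and the homotopy $f^s$, our family is homotopic to the extension of $f_z^0$, for some family $f_z$ in $\E_0(W_0)$. This extension has the following properties:
\begin{enumerate}
\item its derivative along $y\cdot\partial_y$ is positive off $L$;
\item on $W_0$ it is an affine function of $f_z$;
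\item on $L\setminus(W_0\cup\alpha)$ its derivative along $x\cdot\partial_x$ is positive.
\end{enumerate}
The admissible functions with these properties form a convex set. It is therefore enough to find a family of Stein type which has them.

Extend $f_z$ to $L$ by $|x|^2$, and regard it as a function of $(t,x)$. For a large constant $C$, all the functions $G_z=f_z+C|y|^2$ are strictly plurisubharmonic on $T_1$. Choose an affine function $\ell_-$ of $u$ with $0<\ell_-<u_-/2$ on $T_1$. Choose an affine function $\ell_+$ of $\chi_0$ which is negative on $\{u\leq u_+\}$ and larger than $\ell_-$ and all the $G_z$ on $\partial T_1$.

Let $\rho_z$ be the regularized maximum of $\ell_-$, $G_z$ and $\ell_+$ on $T_1$, and let $\rho_z=\ell_+$ outside $T_1$. Then $\rho_z=\ell_-$ near $\alpha$. On $W_0$ we have $f_z\geq u_-$, so $\rho_z=f_z$ there. Properties (1) and (3) hold for each of the three functions, hence for $\rho_z$. After an affine normalization, $\rho_z$ is the required family.
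\end{proof}

\begin{main}\label{B}
Let $k=1$ and $p=2$, or let $k=2p-4$ with $p$ an odd prime. Let $X$ be a compact complex-hyperbolic manifold of complex dimension $n\geq3k+7$, and let $\nu\geq1$. There are a finite cover $X'$ and a metric $g\in\K(X')$ such that the image of
\[
\pi_k(\K(X'),g)\longrightarrow\pi_k(\M(X'),g)
\]
contains $(\Z/p)^\nu$.
\end{main}

\begin{proof}
By Theorem \ref{FO}(b), there is a subgroup $(\Z/p)^\nu$ of $\pi_k(\mathcal D)$ on which $\iota_*$ is injective. Represent its generators by a based family $\varphi_z$ over a wedge of $k$-spheres. By Proposition \ref{families} and Corollary \ref{reduction}, on some finite cover $X'$ the family $(\varphi_z)_*g_0$ is homotopic in $\M(X')$ to a family $g_z$ in $\K(X')$.

By Theorem \ref{FO}(a), the first family generates a copy of $(\Z/p)^\nu$ in $\pi_k(\M(X'),g_0)$. Let $g$ be the value of $g_z$ at the base point. The path traced by the base point during the homotopy identifies this copy with the subgroup of $\pi_k(\M(X'),g)$ generated by the family $g_z$.
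\end{proof}

\end{document}
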